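\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm0}{Theorem}
\newtheorem{cor0}[thm0]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem0}[thm0]{Remark}

\title{Nodes of plane curves and the size of Galois covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Adding nodes to a plane curve can make the fundamental group of its complement
non-abelian. We determine, up to a constant, how large a cover must be to
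detect this. Let $C$ be an irreducible curve of degree $d$ with $\kappa$ cusps and
any number of nodes. Then a non-cyclic cover branched along $C$ has degree at
least a constant times $d/\sqrt\kappa$, and this order is attained. We also give
a polynomial lower bound for the dimension of a non-abelian linear
representation over any field. Both bounds are proved for arbitrary reduced
curves, in terms of the singular points which are not nodes.
\end{abstract}
\maketitle

\section*{Introduction}

Let $C_0$ be a \emph{nodal degeneration} of a reduced complex plane curve $C_t$.
That is, the two curves have equally many irreducible components, and $C_0$ has
the singularities of $C_t$ together with some new nodes. The degeneration is
\emph{simple} if there is one new node. It induces an epimorphism
$h_t:\pi_1(\PP^2\setminus C_0)\to\pi_1(\PP^2\setminus C_t)$, and one would like
to know how much of the group is created by the nodes.

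Several classical theorems say that it is little. A curve with nodes only has an
abelian group. This was asserted by Zariski \cite{Z29} and proved by Fulton
\cite{Fu} and Deligne \cite{De}. The Alexander polynomial of an irreducible
curve is computed without reference to its nodes \cite{Z31,Es,Li82}. On the
other hand, Zariski \cite{Z36} found curves whose group does depend on the
nodes. Artal, Cogolludo and Tokunaga \cite{ACT} constructed infinitely many
simple nodal degenerations for which $\ker h_t$ is detected by small Galois
covers, for instance dihedral ones.

For the whole group, the general criterion is that of Nori \cite{No}; see also
\cite[\S2]{Li21}. An irreducible curve of degree $d$ with $\delta$ nodes and
$\kappa$ cusps has a cyclic group if $d^2>6\kappa+2\delta$. Here the nodes do
count, and $2\delta$ can be almost $d^2$. In terms of the geometric genus $g$
the condition reads $4\kappa<3d+2g-2$. It can therefore fail when the cusps are
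very sparse. This happens for the branch curves of generic projections of a
fixed surface under growing multiples of a polarization, which have $O(d)$
cusps.

In this article we remove the nodes from Nori's inequality, for all covers of
bounded degree and all linear representations of bounded dimension.

\medbreak
Let $C=C_1\cup\dots\cup C_s$ be any reduced plane curve, with $C_i$ irreducible
of degree $d_i$. Let $\widetilde\PP\to\PP^2$ be the minimal sequence of blow-ups
after which the total transform of $C$ has only nodes. The nodes of $C$ are not
blown up. If $\widetilde C_i$ is the strict transform of $C_i$, we put
\[
w_i:=d_i^2-\widetilde C_i^{\,2}.
\]
A node contributes $0$ to $w_i$ and a cusp contributes $6$. Any other singular
point contributes at most six times its $\delta$-invariant
(Lemma~\ref{lem:w}). By a \emph{cover branched in $C$} we mean a finite morphism
from an irreducible normal surface to $\PP^2$ which is \'etale outside $C$. The
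commutator subgroup of a group $G$ is denoted by $G'$.

\begin{thm0}\label{thm:1}
Let $G$ be the group of a Galois cover branched in $C$. If $G'$ has a
non-trivial representation of dimension $r$ over some field, then
$d_i^2\le 36\,r^8w_i$ for some $i$.

In particular, if $d_i^2>36\,r^8w_i$ for all $i$, then every homomorphism
$\pi_1(\PP^2\setminus C)\to\GL_r(k)$, for every field $k$, has abelian image.
\end{thm0}

For the degree of a cover we obtain the exact order of magnitude.

\begin{thm0}\label{thm:2}
There is an absolute constant $c$ such that the following holds.
\begin{enumerate}[\rm(i)]
\item If $d_i^2>cN^2w_i$ for all $i$, then every cover of degree $N$ branched in
$C$ is Galois with abelian group. For large $N$ one can take $c=32$.
\item For every $N\ge5$ there is an irreducible curve with nodes and cusps
which satisfies $d^2>\frac1{18}N^2w$ and is the branch curve of a cover of
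degree $N$ with monodromy group $\mathfrak S_N$.
\end{enumerate}
\end{thm0}

When all $w_i$ vanish, either theorem gives Fulton's theorem. The case $r=1$ of
Theorem~\ref{thm:1} concerns metabelian covers, which is the setting of
Alexander invariants.

The numbers $d_i$ and $w_i$ do not change in a nodal degeneration, and $h_t$
induces an isomorphism on first homology. Hence we have the following.

\begin{cor0}\label{cor:deg}
Let $C_0$ be a nodal degeneration of $C_t$, with any number of new nodes. If
$d_i^2>cN^2w_i$ for all $i$, then $\ker h_t$ lies in every subgroup of index at
most $N$. If $d_i^2>36\,r^8w_i$ for all $i$, then $\ker h_t$ lies in the kernel
of every representation of dimension at most $r$ over every field.
\end{cor0}

The curves of \cite{Z36} have few cusps, and their groups surject onto large
symmetric groups. The next statement shows that something of this kind is
unavoidable.

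\begin{cor0}\label{cor:alt}
For every $n$ there is a constant $c_n$ with the following property. If
$d_i^2>c_nw_i$ for all $i$, then the group of every non-abelian Galois cover
branched in $C$ has the alternating group $\mathfrak A_n$ as a subquotient.
\end{cor0}

The arguments of Fulton and Nori force the components of the ramification curve
of a Galois cover to meet one another. For generic covers, the Hodge index
theorem on these components was also exploited by Kulikov \cite{Ku}. We use
instead the Bogomolov inequality for filtered local systems, discussed by
Simpson \cite{Si} and proved over $\CC$ by Mochizuki \cite{Mo}. We need it over
finite fields and include a proof in \S\ref{sec:bog}. The main point is the
choice of the filtration in \S\ref{sec:loc}. It is automatically semistable,
and each node contributes positively to the inequality because its two
meridians commute.

\begin{rem0}
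The hypotheses do not imply that the whole group is abelian, as
\S\ref{sec:ex} shows. They fail for the curves of \cite{ACT}, which contain
lines with $w_i\ge1$. We do not determine the best exponent of $r$ in
Theorem~\ref{thm:1}; it lies between $2$ and $8$. Theorem~\ref{thm:2}(i) and
Corollary~\ref{cor:alt} use the classification of finite simple groups, while
Theorem~\ref{thm:1} does not.
\end{rem0}

\section{Preliminaries}\label{sec:prel}

We have $w_i=\sum_q m_q(C_i)^2$, where $q$ runs over the centers of the
blow-ups and $m_q$ is the multiplicity of the strict transform at $q$.

\begin{lem}\label{lem:w}
The centers over a singular point $P$ of $C$ satisfy
$\sum_q m_q(C)^2\le6\delta_P$.
\end{lem}

\begin{proof}
At a center of multiplicity one, the curve is tangent to an exceptional curve or
passes through two of them. In both cases the center is proximate to a center
$q$ with $m_q\ge2$. At most $m_q$ centers are proximate to $q$. So the sum is at
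most $\sum_{m_q\ge2}(m_q^2+m_q)\le3\sum m_q(m_q-1)=6\delta_P$.
\end{proof}

Let $k$ be a finite field and $M$ a $k$-vector space of dimension $n$. A
\emph{filtration} of $M$ is a formal sum $F=\sum_{j=1}^l c_j[U_j]$, where
$0\ne U_1\subsetneq\dots\subsetneq U_l=M$ is a flag, the $c_j$ are real, and
$c_j>0$ for $j<l$. The \emph{weight} of a non-zero vector is the sum of the
$c_j$ for which it lies in $U_j$. The filtrations whose flags are adapted to a
given basis form an \emph{apartment}, identified with $\RR^n$ by the weights of
the basis. Any two flags have a common adapted basis, and
\[
\Big\langle\sum c_j[U_j],\sum c'_h[U'_h]\Big\rangle
:=\sum c_jc'_h\dim(U_j\cap U'_h)
\]
is the standard scalar product in every apartment containing both filtrations.

With the resulting distance, the set $\cB(M)$ of filtrations is a locally
compact CAT(0) Euclidean building. It is the tangent cone at a vertex of the
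extended Bruhat--Tits building of $\GL_n(k((t)))$. It splits as
$\RR[M]\times\cB_0(M)$, where $\cB_0(M)$ is defined by
$\langle F,[M]\rangle=0$. The sum $F+F'$ taken in a common apartment is twice
the midpoint of $F$ and $F'$, so it is well defined. Two filtrations are
\emph{compatible} if the union of their flags is a flag.

The formula for the scalar product gives two properties.
\begin{enumerate}[(F1)]
\item The function $f(U)=\langle F,[U]\rangle$ on subspaces satisfies
\[f(U+U')+f(U\cap U')\ge f(U)+f(U').\]
\item Passing to the induced filtrations on $U\oplus M/U$ preserves norms and
does not decrease scalar products.
\end{enumerate}

Let $X$ be a smooth complex projective surface and $D=\bigcup D_i$ a curve on
$X$ with only nodes. Let $\delta_i$ be the number of nodes of $D_i$. A
\emph{filtered local system} on $(X,D)$ consists of a local system $\cM$ of
finite-dimensional $k$-vector spaces on $X\setminus D$ and, for each $i$, a
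filtration $F_i$ of $\cM$ by local subsystems on a punctured tubular
neighborhood of $D_i\setminus\operatorname{Sing}D$. We require the weights to be
rational. Near a node $P$ of $D$, the two branches give two filtrations
$F_P,F'_P$ of the same stalk. We put
\[
Q(\cM):=\sum_i(D_i^2-2\delta_i)\,|F_i|^2
+2\sum_{P\in\operatorname{Sing}D}\langle F_P,F'_P\rangle .
\]
Fix a nef class $H$ with $H^2>0$. The \emph{degree} of a local subsystem $\cU$
is $\sum_i(H\cdot D_i)\langle F_i,[\cU]\rangle$. We call $\cM$
\emph{semistable} if $\deg\cM=0$ and $\deg\cU\le0$ for all $\cU\subset\cM$.

\section{An example of nodal degeneration}\label{sec:ex}

Let $B$ be a general smooth plane curve of degree $N\ge5$ and let $C$ be its
dual. By Pl\"ucker's formulas, $C$ has degree $d=N(N-1)$, and its singularities
are $\kappa=3N(N-2)$ cusps and some nodes. The surface
$\{(x,L)\mid x\in B\cap L\}$ is a cover of degree $N$ of the dual plane. It is
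branched along $C$, with monodromy group $\mathfrak S_N$. Moreover
\[
\frac{d^2}{w}=\frac{N(N-1)^2}{18(N-2)}>\frac{N^2}{18}.
\]
This proves Theorem~\ref{thm:2}(ii). It also shows that the exponent in
Theorem~\ref{thm:1} cannot be lowered below $2$.

This cover owes its existence to the nodes. Since $\kappa<3d$, the nodes can be
smoothed one at a time while the other singular points are kept
\cite[Ch.~VIII]{ZAS}. The last curve obtained has only cusps and satisfies
$d^2>6\kappa$, so its group is cyclic by Nori's theorem. At some step,
therefore, the monodromy fails to factor through $h_t$. This step is a simple
nodal degeneration for which $\ker h_t$ is not contained in some subgroup of
index $N$. So the first assertion of Corollary~\ref{cor:deg} is also optimal up
to the constant.

\section{An inequality for filtered local systems}\label{sec:bog}

\begin{prop}\label{prop:bog}
A semistable filtered local system over a finite field satisfies $Q(\cM)\le0$.
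\end{prop}

The proof follows the pattern of the Kobayashi--Hitchin correspondence, with
$\cB_0(M)$ in place of the space of Hermitian metrics. In particular, stability
enters through a rescaling argument as in \cite{UY}. Harmonic maps to buildings
with logarithmic growth are studied in \cite{BDDM}.

\subsection{Harmonic maps}\mbox{}

Let $\cB$ be a product of Euclidean spaces and buildings $\cB_0(M)$. A map from
a Riemannian manifold to $\cB$ is \emph{harmonic} if it locally minimizes
energy. We use the following results of Gromov--Schoen and Korevaar--Schoen. For
(H1) and (H2) see \cite[\S\S1--3]{GS} and \cite{KS}. For (H3) see
\cite[Theorem~6.4]{GS}, and also \cite{BDM}.

\begin{enumerate}[(H1)]
\item On a bounded smooth domain, for each map $u_0$ of finite energy there is a
harmonic map $u$ with $\dist(u,u_0)\in W^{1,2}_0$.
\item Harmonic maps are locally Lipschitz. They satisfy
$\Delta|u|^2\ge2|\nabla u|^2$ and $\Delta\dist^2(u,v)\ge0$ weakly. A locally
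uniformly bounded sequence of harmonic maps has a subsequence converging locally
uniformly to a harmonic map.
\item Call a point \emph{regular} if $u$ maps a neighborhood of it into an
apartment. The other points form a closed set of Hausdorff codimension at least
$2$. On each compact subdomain there are Lipschitz functions $0\le\psi_j\le1$,
vanishing near this set and tending to $1$ outside it, such that
$\int|\nabla\nabla u|\,|\nabla\psi_j|\to0$.
\end{enumerate}

From now on the domain is an open subset of a K\"ahler surface, and
$dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. For a smooth map $v=(v_a)$
to a Euclidean space put $\eta(v):=\sum_a d^cv_a\wedge dd^cv_a$. This form is
invariant under isometries of the target. It is therefore defined on the regular
set of a harmonic map $v$ to $\cB$. There each $dd^cv_a$ is a primitive real
$(1,1)$-form, so
\begin{equation}\label{eq:sign}
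d\eta(v)=\sum_a dd^cv_a\wedge dd^cv_a=-|dd^cv|^2\,\mathrm{vol}.
\end{equation}

\begin{lem}\label{lem:stokes}
If $v$ is harmonic, then $\eta(v)$ and $d\eta(v)$ are locally integrable, and
the second is the differential of the first in the sense of currents.
\end{lem}

\begin{proof}
Let $\chi\ge0$ be smooth with compact support. Apply Stokes' theorem to
$\chi^2\psi_j\eta(v)$. By \eqref{eq:sign}, (H3) and the Lipschitz bound, the
numbers $I_j=\int\chi^2\psi_j|dd^cv|^2$ satisfy
$I_j\le\mathrm{const}\cdot I_j^{1/2}+o(1)$. By Fatou's lemma, $|dd^cv|$ is
locally square integrable. Now apply Stokes' theorem to $\chi\psi_j\eta(v)$ and
let $j\to\infty$.
\end{proof}

\begin{lem}\label{lem:remov}
A bounded harmonic map $v$, defined on a ball minus a complex curve, extends to
a harmonic map on the ball.
\end{lem}

\begin{proof}
There are cutoff functions which vanish near the curve and tend to $1$, and
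whose gradients tend to $0$ in $L^2_{\rm loc}$. Together with
$\Delta|v|^2\ge2|\nabla v|^2$, they show that $v$ is a map of finite energy on
any smaller ball. On such a ball let $v'$ be given by (H1) with $u_0=v$. The
function $\dist^2(v,v')$ is bounded and subharmonic off the curve, hence
subharmonic. It lies in $W_0^{1,2}$, so it vanishes.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bog}}\mbox{}

\emph{Step 1: blowing up.} Blow up a node of $D$ with filtrations $F,F'$, and
give the exceptional curve the filtration $F+F'$, which is invariant under the
local monodromy. Then $Q$ changes by
\[
-|F|^2-|F'|^2-|F+F'|^2-2\langle F,F'\rangle
+2\langle F,F+F'\rangle+2\langle F',F+F'\rangle=0 .
\]
Degrees with respect to the pull-back of $H$ are also unchanged. So we may
assume that all $D_i$ are smooth.

\medbreak
\emph{Step 2: removing the monodromy.} Let $e$ be the order of the monodromy
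group. By Kawamata's covering lemma \cite[Theorem~1-1-1]{KMM}, there is a finite
Galois cover $X_1\to X$ with $X_1$ smooth, such that each $D_i$ pulls back to $e$
times a smooth curve and these curves cross normally. The pull-back of $\cM$
extends to $X_1$. The compositum $Y$ of $X_1$ with the monodromy cover is thus
\'etale over $X_1$ and Galois over $X$, say with group $\Gamma$.

On $Y$ the local system is a constant space $M$, and each component of the
preimage of $D$ carries a filtration of $M$. The number $Q$ is multiplied by
$|\Gamma|/e^2$. The $\Gamma$-invariant subspaces of $M$ correspond to the local
subsystems of $\cM$, and their degrees are multiplied by $|\Gamma|/e$. By (F1),
the subspaces of maximal degree are closed under sums. The largest of them is
$\Gamma$-invariant, so the maximal degree is $0$.

We may therefore assume that $\cM=M$ is constant. Then
\[
Q=\sum_{i,j}(D_i\cdot D_j)\langle F_i,F_j\rangle .
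\]

\emph{Step 3: further reductions.} Suppose that $\deg U=0$ for some subspace
$0\ne U\ne M$. Then $U$ and $M/U$ are semistable, and $Q(M)\le Q(U)+Q(M/U)$ by
(F2). By induction on $\dim M$ we may assume that
\begin{equation}\label{eq:stable}
\deg U<0\quad\text{for all subspaces }0\ne U\ne M.
\end{equation}

Write $F_i=b_i[M]+F_i^0$ with $F_i^0\in\cB_0(M)$. Since
$H\cdot\sum b_iD_i=0$, the Hodge index theorem gives $(\sum b_iD_i)^2\le0$.
Replacing $F_i$ by $F_i^0$ does not change degrees and does not decrease $Q$. So
we assume that $F_i\in\cB_0(M)$.

At a node with filtrations $F,F'$, successive blow-ups as in Step~1 produce
$aF+bF'$ for any prescribed coprime positive integers $a,b$. Finitely many
rational rays divide the quadrant $a,b\ge0$ into sectors, on each of which the
coordinates of $aF+bF'$ are in a fixed order. After finitely many blow-ups,
therefore, $F_i$ and $F_j$ are compatible whenever $D_i$ meets $D_j$.

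Finally, $M$ has finitely many subspaces. So we can replace $H$ by a nearby
ample class and keep \eqref{eq:stable}. Fix a K\"ahler form in this class. We may
assume that $D\neq\emptyset$.

\medbreak
\emph{Step 4: a harmonic map.} Let $s_i$ be the canonical section of
$\mathcal O(D_i)$. Choose Hermitian metrics such that
$\varphi_i:=-\log\|s_i\|^2$ is non-negative and supported in a small
neighborhood of $D_i$. We require that two of the supports meet only if the
curves do. The form $dd^c\varphi_i$ extends to a smooth form $\theta_i$
representing $c_1(D_i)$. Likewise $\Delta\varphi_i$ extends to a smooth function
$\tau_i$, and $\int_X\tau_i$ is a fixed positive multiple of $H\cdot D_i$. Put
$u_0:=\sum\varphi_iF_i$. We claim that there is a harmonic map
$u:X\setminus D\to\cB_0(M)$ at bounded distance from $u_0$.

For large regular values $t$ of $\sum\varphi_i$, let $u_t$ be the map given by
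(H1) on $X_t=\{\sum\varphi_i<t\}$, extended by $u_0$ outside $X_t$. Put
\[
g_t:=\sqrt{1+\dist^2(u_t,u_0)}-1,\qquad
a_{i,t}:=\frac{\langle u_t,F_i\rangle-\langle u_0,F_i\rangle}{1+g_t}.
\]
At a point of $\supp\varphi_i$, the filtrations $u_t$, $u_0$, $F_i$ lie in one
apartment, so $|a_{i,t}|\le|F_i|$ there. We show that
\begin{equation}\label{eq:sub}
\Delta g_t\ge-\sum_i a_{i,t}\tau_i\quad\text{weakly on }X.
\end{equation}

Let $P\in X_t$ be a regular point. Let $A$ be an apartment containing the image
of a neighborhood of $P$, and put $I=\{i\mid P\in\supp\varphi_i\}$. The $F_i$
with $i\in I$ are compatible. For $x\in A$ and $y\in\RR_{\ge0}^I$ we thus have
\[
\dist^2\Big(x,\sum y_iF_i\Big)
=|x|^2-2\sum y_i\langle x,F_i\rangle+\Big|\sum y_iF_i\Big|^2 .
\]
The function $\Phi(x,y)=\sqrt{1+\dist^2(x,\sum y_iF_i)}$ is Lipschitz, and it is
convex because $\cB_0(M)$ is CAT(0). Its partial derivatives in $y$ are
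continuous and equal $-a_{i,t}(P)$ at $(u_t(P),\varphi(P))$. Hence $\Phi$ has a
supporting affine function at this point with these $y$-coefficients. (If some
$\varphi_i(P)=0$, take a limit of supporting functions at interior points.)
Compose it with $(u_t,\varphi)$. Since $u_t$ is harmonic, we get a smooth
function touching $1+g_t$ from below at $P$, whose Laplacian at $P$ is
$-\sum a_{i,t}\tau_i$. Thus \eqref{eq:sub} holds on the regular set in the
barrier sense, hence weakly.

The inequality extends to $X_t$, because $g_t$ is locally Lipschitz and the
singular set has codimension at least $2$. To extend it to $X$, test it against
$\chi\min(g_t/\varepsilon,1)\in W^{1,2}_0(X_t)$, where $\chi\ge0$ is smooth on
$X$, and let $\varepsilon\to0$. As $a_{i,t}=0$ wherever $g_t=0$, this gives
\eqref{eq:sub}.

Let $R_t$ be the mean of $g_t$ over $X$. By \eqref{eq:sub} and Green's formula,
$g_t\le R_t+\mathrm{const}$, with a constant independent of $t$. If $R_t$ stays
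bounded along some sequence $t\to\infty$, the claim follows from (H2).

Suppose that $R_t\to\infty$. Along a subsequence, the harmonic maps $u_t/R_t$
converge on $X\setminus D$ to a harmonic map $v$, and $g_t/R_t\to|v|$ boundedly.
So $|v|\le1$ and $|v|$ has mean $1$, that is, $|v|=1$. By (H2), $v$ is a
constant $F\ne0$. It follows that $a_{i,t}\to\langle F,F_i\rangle$. Integrating
\eqref{eq:sub} over $X$ and passing to the limit gives
\[
\sum_i(H\cdot D_i)\langle F,F_i\rangle\ge0 .
\]
If $F=\sum c_j[U_j]$, the left side is $\sum c_j\deg U_j$. Since $F$ is a
non-zero element of $\cB_0(M)$, its flag contains a proper subspace. So this sum
is negative by \eqref{eq:stable}. This contradiction proves the claim.

\medbreak
\emph{Step 5: the value of $Q$.} Near $D_i$, the coefficients in $u_0$ of the
proper subspaces in the flag of $F_i$ tend to infinity. Compare $u$ and $u_0$ in
a common apartment. Since their distance is bounded, the flag of $u$ contains
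that of $F_i$ on a neighborhood of $D_i$. We now change the Hermitian metrics so
that $\supp\varphi_i$ lies in this neighborhood. This changes $u_0$ by a bounded
amount.

Let $P\in X$. Let $U_1\subset\dots\subset U_l=M$ be the union of the flags of
the $F_i$ with $P\in\supp\varphi_i$, and put $U_0=0$. The filtrations whose
flags contain this one form an open subset of $\cB(M)$. Passing to the graded
pieces identifies it isometrically with an open subset of
\[
\RR^l\times\prod_j\cB_0(U_j/U_{j-1}),
\]
and these $F_i$ correspond to vectors of $\RR^l$. Near $P$ and outside $D$ we
can thus write $u=(f,v)$ with $f$ and $v$ harmonic. Both $v$ and
$\hat f:=f-\sum\varphi_iF_i$ are bounded. By Lemma~\ref{lem:remov}, $v$ extends
harmonically across $D$. So does $f+\sum\log|z_i|^2F_i$, where the $z_i$ are
local equations of the $D_i$ through $P$. Hence $\hat f$ is smooth.

The forms $\eta(\hat f)+\eta(v)$ glue to a form $\hat\eta$ on $X$. Indeed, at a
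regular point outside $D$ they equal $\eta(\hat u)$, where
$\hat u=u-\sum\varphi_iF_i$ is computed in any apartment which locally contains
the image of $u$. Lemma~\ref{lem:stokes} gives $\int_Xd\hat\eta=0$. Almost
everywhere,
\[
d\eta(u)=d\hat\eta+2\sum_i\theta_i\wedge dd^c\langle\hat u,F_i\rangle
+\sum_{i,j}\langle F_i,F_j\rangle\,\theta_i\wedge\theta_j .
\]
The function $\langle\hat u,F_i\rangle=\langle\hat f,F_i\rangle$ is smooth on a
neighborhood of the support of the closed form $\theta_i$. So the middle terms
integrate to zero. Therefore $Q=\int_Xd\eta(u)$, which is at most $0$ by
\eqref{eq:sign}.\qed

\section{Some local systems attached to Galois covers}\label{sec:loc}

Let $G$ be a finite quotient of $\pi_1(\PP^2\setminus C)$. Let $T_i\subset G$ be
the conjugacy class of the meridians of $C_i$. These classes generate $G$.

\begin{lem}\label{lem:orbit}
If $d_i^2>w_i$ for all $i$, then $G'$ acts transitively on each $T_i$.
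\end{lem}

\begin{proof}
For $i\ne j$, the Cauchy--Schwarz inequality gives
$\widetilde C_i\cdot\widetilde C_j\ge d_id_j-\sqrt{w_iw_j}>0$. So the two curves
meet at a node, and each $\alpha\in T_i$ commutes with some element of $T_j$.
Thus the centralizer of $\alpha$ surjects onto $G/G'$.
\end{proof}

\begin{prop}\label{prop:key}
Suppose that $G'$ acts transitively on $T=T_i$. Let $M$ be a representation of
$G'$ over a finite field. Suppose given non-zero vectors $v_\alpha\in M$ and
subspaces $Z_\alpha\subset M$ of codimension $m$, depending $G'$-equivariantly on
$\alpha\in T$, such that:
\begin{enumerate}[\rm(i)]
\item the vectors $v_\alpha$ span $M$;
\item whenever $\alpha,\beta\in T$ commute, $v_\beta\in Z_\alpha$ and
$\codim(Z_\alpha+Z_\beta)\ge q$.
\end{enumerate}
Then $q\,d_i^2\le m(m+1)\,w_i$.
\end{prop}

\begin{proof}
Let $\ell_\alpha\subset Z_\alpha$ be the line spanned by $v_\alpha$. Consider
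the filtration
\[
F_\alpha:=m[\ell_\alpha]+[Z_\alpha]-[M].
\]
It has the weight $m$ once and the weight $-1$ with multiplicity $m$, and its
other weights are $0$. So $\langle F_\alpha,[M]\rangle=0$ and
$|F_\alpha|^2=m(m+1)$. If $\alpha$ and $\beta$ commute, then
$\ell_\beta\subset Z_\alpha$ and $\ell_\alpha\subset Z_\beta$, and hence
\begin{equation}\label{eq:node}
\langle F_\alpha,F_\beta\rangle
=m^2\dim(\ell_\alpha\cap\ell_\beta)+\codim(Z_\alpha+Z_\beta)\ge q .
\end{equation}
By (i) and transitivity, a proper $G'$-submodule $U$ of $M$ does not contain
$v_\alpha$. Hence
\begin{equation}\label{eq:ss}
\langle F_\alpha,[U]\rangle=\dim(U\cap Z_\alpha)-\dim U\le0 .
\end{equation}

Let $\widetilde M=\bigoplus_{g\in G/G'}gM$ be the induced representation of $G$,
and put $\widetilde F_\alpha=\bigoplus_g gF_{g^{-1}\alpha g}$. This filtration
depends $G$-equivariantly on $\alpha$. Let $W\subset\widetilde M$ be a
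submodule. Filter $\widetilde M$ by the partial direct sums. The graded pieces of
$W$ are $G'$-submodules of the summands. So (F2) and \eqref{eq:ss} give
$\langle\widetilde F_\alpha,[W]\rangle\le0$, with equality for
$W=\widetilde M$.

Take $X=\widetilde\PP$. Let $D$ be the total transform of $C$, let $H$ be the
pull-back of a line, and let $\cM$ be the local system defined by
$\widetilde M$. The meridian is central in the fundamental group of a punctured
tubular neighborhood of $\widetilde C_i\setminus\operatorname{Sing}D$. If
$\alpha$ is its image in $G$, then $\widetilde F_\alpha$ is therefore a
filtration by local subsystems there. We give all the other components of $D$
the zero filtration. By the previous paragraph, $\cM$ is semistable.

Let $\delta$ be the number of nodes of $\widetilde C_i$. At each of them the two
meridians commute. Proposition~\ref{prop:bog} and \eqref{eq:node} give
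\[
0\ge\frac{Q(\cM)}{[G:G']}\ge(d_i^2-w_i-2\delta)\,m(m+1)+2\delta q .
\]
Since $q\le m$, the right side is a non-increasing function of $\delta$. As
$2\delta\le d_i^2$, we may replace $2\delta$ by $d_i^2$, which gives the
assertion.
\end{proof}

We fix some notation for the next two sections. Assume that $d_i^2>w_i$ for all
$i$. Let $K$ be a normal subgroup of $G'$ such that $S=G'/K$ is simple, and let
$\overline G$ be the quotient of $G$ by the intersection of the conjugates of
$K$. If $S$ is abelian, so is $\overline G'$.

If $S$ is not abelian, $\overline G'$ is a direct product of copies of $S$. One
of them, $S_1$, maps isomorphically onto $S$, and the others generate the image
of $K$. Since the $T_i$ generate $G$, one of them, say $T$, contains an element
which does not centralize $S_1$. By Lemma~\ref{lem:orbit}, no element of $T$
centralizes $S_1$. All elements of $T$ permute the factors in the same way. We
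denote by $(S_1,\dots,S_e)$ the cycle through $S_1$, with indices taken modulo
$e$.

\section{Proof of Theorem \ref{thm:1}}

We write $[\alpha,\gamma]=\alpha^{-1}\gamma^{-1}\alpha\gamma$.

\begin{lem}\label{lem:third}
There is a class $T=T_i$ with the following property. Let $t\in T$, and let
$\alpha,\beta\in T$ commute. Then there is $\gamma\in T$ such that neither
$[\alpha,\gamma]$ nor $[\beta,\gamma]$ lies in $K\cap tKt^{-1}$.
\end{lem}

\begin{proof}
We may assume that $G=\overline G$.

Suppose first that $S$ is abelian. We write $G'$ additively, as a module over
the abelian group $G/G'$. By Lemma~\ref{lem:orbit}, each $T_i$ becomes a single
central element modulo $[G',G]$. Hence $G'=[G',G]=\sum_i(1-\alpha_i)G'$, where
$\alpha_i\in T_i$. Iterating, we get $G'=\sum_i(1-\alpha_i)^2G'$. Choose
$T=T_i$ such that $(1-\alpha_i)^2G'\not\subset K$. The elements of $T$ are the
$\gamma=\alpha x$ with $x\in(1-\alpha)G'$, and $[\alpha,\gamma]=(1-\alpha)x$. So
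$[\alpha,\gamma]\notin K$ for some $\gamma$. If $\beta=\alpha y$ commutes with
$\alpha$, then $[\beta,\gamma]=(1-\alpha)(x-y)=[\alpha,\gamma]$.

Now let $S$ be non-abelian, and take $T$ and $e$ as in \S\ref{sec:loc}. Suppose
that $e\ge3$. Take $1\ne x\in S_1$ and $\gamma=x^{-1}\alpha x$. Writing
$x^g=g^{-1}xg$ and using $\alpha\beta=\beta\alpha$, we find
\[
[\beta,\gamma]=(x^{-1})^{\beta}\,x^{\alpha\beta}\,(x^{-1})^{\alpha}\,x .
\]
The first three factors lie in simple factors other than $S_1$, so
$[\beta,\gamma]\notin K$. The same applies with $\alpha$ in place of $\beta$.

Suppose finally that $e\le2$, and put $R=S_1\times\dots\times S_e$. Then
$K\cap tKt^{-1}$ is the centralizer of $R$ in $G'$, so we may work in $\Aut R$.
For $\gamma\in T$, the subgroup $[R,\gamma]$ is normal in $R$ and projects
non-trivially to each factor. So it equals $R$. In particular
$R\subset\langle T\rangle$.

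Assume that every element of $T$ commutes in $\Aut R$ with $\alpha$ or with
$\beta$. Since $\beta$ does not centralize $R$, some $\gamma\in T$ does not
commute with $\beta$. Let $L$ be the subgroup generated by all such $\gamma$. It
is centralized by $\alpha$. It is normalized by its generators and by the
centralizer of $\beta$, hence by $T$, hence by $R$. Thus
$L\supset[R,\gamma]=R$, and $\alpha$ centralizes $R$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:1}}]
A representation of a finitely generated group is defined over a finitely
generated domain. Reducing modulo a suitable maximal ideal, we obtain a
representation over a finite field in which a given non-identity matrix remains
different from the identity. So the second assertion follows from the first. In
the first we may assume that the non-trivial representation
$\rho:G'\to\GL_r(k)$ is defined over a finite field. We may also assume that
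$d_i^2>w_i$ for all $i$.

Let $K$ be a maximal normal subgroup of $G'$ containing $\ker\rho$. Take $T=T_i$
as in Lemma~\ref{lem:third}, and fix $t\in T$. Define representations of $G'$ by
$\rho_j(x)=\rho(t^{-j}xt^j)$. For $\gamma\in T$ put
\[
\gamma_j:=\rho(t^{-j-1}\gamma t^j),\qquad
x_\gamma:=(\gamma_0,\gamma_1,\gamma_2)\in E:=\operatorname{Mat}_r(k)^3 .
\]
The map $\gamma\mapsto x_\gamma$ is equivariant if $x\in G'$ acts on the $j$-th
component by $A\mapsto\rho_{j+1}(x)A\rho_j(x)^{-1}$. Let $M\subset E\otimes E$
be the span of the vectors $v_\gamma=x_\gamma\otimes x_\gamma$. Let $Z_\alpha$
be the span of those $v_\gamma$ for which $\gamma$ commutes with $\alpha$. The
tensors $v_\gamma$ are symmetric, so
\[
m+1\le\dim M\le\tfrac12\cdot3r^2(3r^2+1)\le6r^4 .
\]

For $j=0,1$ the matrix $\alpha_{j+1}\gamma_j-\gamma_{j+1}\alpha_j$ is a linear
function of $x_\gamma$. It vanishes exactly when $\rho_j([\alpha,\gamma])=1$.
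Let $\alpha$ and $\beta$ commute, and let $\gamma$ be given by
Lemma~\ref{lem:third}. One entry of these two matrices defines a linear form
$\lambda$ on $E$ with $\lambda(x_\gamma)\ne0$, and $\lambda(x_{\gamma'})=0$ for
all $\gamma'$ commuting with $\alpha$. There is a similar form $\lambda'$ for
$\beta$. Then $\lambda\otimes\lambda'$ vanishes on $Z_\alpha+Z_\beta$ but not at
$v_\gamma$. So Proposition~\ref{prop:key} applies with $q=1$ and gives
$d_i^2\le36\,r^8w_i$.
\end{proof}

A finite simple group of Lie type, whose ambient algebraic group has rank $l$,
acts non-trivially on the Lie algebra of that group. This Lie algebra has
dimension at most $4l^2$.

\begin{proof}[Proof of Corollary {\rm\ref{cor:alt}}]
Let $S$ be a simple quotient of $G'\neq1$. If $c_n=36\,r^8$, then $S$ has no
non-trivial representation of dimension at most $r$ over any field. For large
$r$, the classification shows that $S$ is an alternating group of large degree
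or a classical group of large rank. In the second case its Weyl group contains
$\mathfrak A_n$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}

Part (ii) was proved in \S\ref{sec:ex}. For part (i), Theorem~\ref{thm:1} will
suffice for all simple groups except the alternating ones. For these we use
smaller representations.

\begin{lem}\label{lem:perm}
Let $\alpha,\beta$ be commuting permutations of a finite set $\Pi$, and let $p$
be the number of points moved by both. Then the codimension of
$k[\Pi]^\alpha+k[\Pi]^\beta$ in $k[\Pi]$ lies between $p/4$ and $p$.
\end{lem}

\begin{proof}
We may assume that $\langle\alpha,\beta\rangle$ is transitive. Then all cycles
of $\alpha$ have the same length $a$, all cycles of $\beta$ have the same length
$b$, and $|\Pi|\le ab$. The codimension is $|\Pi|(1-\frac1a-\frac1b)+1$. This is
$0$ if $a=1$ or $b=1$. Otherwise $p=|\Pi|$, and the codimension is at least
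$|\Pi|(1-\frac1a)(1-\frac1b)\ge p/4$.
\end{proof}

\begin{prop}\label{prop:alt}
Let $G$ be the group of a Galois cover branched in $C$. If $G'$ surjects onto
$\mathfrak A_n$ with $n\ge26$, then $d_i^2\le32\,n^2w_i$ for some $i$.
\end{prop}

\begin{proof}
We may assume that $d_i^2>w_i$ for all $i$. We use the notation at the end of
\S\ref{sec:loc} with $S=\mathfrak A_n$, and we may assume that $G=\overline G$.
Let $\Omega_j$ be the set of the $n$ subgroups of index $n$ in $S_j$. Each
$\gamma\in T$ maps $\Omega_j$ bijectively to $\Omega_{j+1}$. Let $k$ be a finite
field of characteristic greater than $n$. Let $V_j\subset k[\Omega_j]$ be the
absolutely irreducible summand of dimension $n-1$. It is enough to satisfy the
hypotheses of Proposition~\ref{prop:key} with $q>0$ and $m(m+1)\le32n^2q$.

\medbreak
\emph{Case $e\ge3$.} Let $M=\bigoplus_{j=1}^3\Hom(V_j,V_{j+1})$, and let
$v_\gamma$ be the triple of maps induced by $\gamma$. The three summands are
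irreducible and pairwise non-isomorphic $G'$-modules, so the $v_\gamma$ span
$M$. Let $Z_\alpha$ be the span of the $v_\gamma$ with $\gamma$ commuting with
$\alpha$. For such $\gamma$, the first component of $v_\gamma$ determines the
other two linearly. So $\dim Z_\alpha\le(n-1)^2$. We can take $q=(n-1)^2$, while
$m(m+1)\le9(n-1)^4$.

\medbreak
\emph{Case $e=2$.} Let $\Pi$ be the set of pairs $\{x,y\}$ with $x\in\Omega_1$
and $y\in\Omega_2$. The group generated by $G'$ and $T$ acts on $k[\Pi]$. The
irreducible $G'$-module $M=V_1\otimes V_2$ is a direct summand for this action,
of codimension $2n-1$. Let $v_\gamma$ be the projection to $M$ of
$\sum_{x\in\Omega_1\cup\Omega_2}\{x,\gamma x\}$, and put $Z_\alpha=M^\alpha$. As
an element of $\Hom(V_1,V_2)$ we have $v_\gamma=\gamma+\gamma^{-1}$. This is
non-zero, since no permutation acts on $V_1$ as $-1$.

Each element of $T$ fixes at most $n$ points of $\Pi$. By Lemma~\ref{lem:perm}
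we can take $q=\frac14(n^2-2n)-2n\ge n^2/8$, while $m(m+1)\le n^4$.

\medbreak
\emph{Case $e=1$.} Let $\Pi$ be the set of two-element subsets of $\Omega_1$.
Then $k[\Pi]\cong M\oplus k[\Omega_1]$ as $\mathfrak S_n$-modules. Here $M$
corresponds to the partition $(n-2,2)$ and is irreducible under
$\mathfrak A_n$. The second summand consists of the functions
$\{x,y\}\mapsto a_x+a_y$. Let $v_\gamma$ be the projection to $M$ of
$f=\sum_{\gamma x\ne x}\{x,\gamma x\}$, and put $Z_\alpha=M^\alpha$.

We check that $v_\gamma\ne0$. The support of $f$ is a non-empty graph of maximal
degree at most $2$. So there are distinct points $x,y,x',y'$ such that $\{x,y\}$
is an edge while $\{x',y'\}$, $\{x,x'\}$ and $\{y,y'\}$ are not. The relation
\[
f\{x,y\}+f\{x',y'\}=f\{x,x'\}+f\{y,y'\},
\]
which holds on the second summand, therefore fails for $f$.

Every element of $T$ moves the same number $a>0$ of points of $\Omega_1$. It
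moves at most $a(n-1)$ pairs, so $m(m+1)\le a^2n^2$. Let $\alpha,\beta\in T$
commute, and let $b$ be the number of points moved by both. At least
$\frac12b(n-1)+(a-b)^2$ pairs meet both supports. Such a pair is moved by both
permutations unless it is a $2$-cycle of one of them, and there are at most $2b$
exceptions. Applying Lemma~\ref{lem:perm} to $\Pi$ and to $\Omega_1$, we get
\[
\codim(Z_\alpha+Z_\beta)\ge\frac{b(n-13)}8+\frac{(a-b)^2}4
\ge\frac{b^2+(a-b)^2}{16}\ge\frac{a^2}{32}.
\]
So we can take $q=a^2/32$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:2}(i)}]
Suppose that the monodromy group $G\subset\mathfrak S_N$ of the cover is not
abelian, and let $S$ be a simple quotient of $G'$. Consider the pointwise
stabilizers in $G'$ of $\{1,\dots,j\}$ for $0\le j\le N$. Each has index at most
$N$ in the previous one. The first of them which does not surject onto $S$ gives
a proper subgroup of $S$ of index at most $N$. So $S$ embeds in $\mathfrak S_N$.
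We go through the classification.

If $S=\mathfrak A_n$ with $n\ge26$, then $n\le N$, and
Proposition~\ref{prop:alt} gives $d_i^2\le32N^2w_i$ for some $i$.

Let $S$ be of Lie type, with ambient algebraic group of rank $l$. By \cite{LS},
the least dimension of a non-trivial complex representation of $S$ grows at
least exponentially with $l$. So $l=O(\log N)$. Theorem~\ref{thm:1} with
$r\le4l^2$ gives $d_i^2\le O\big((\log N)^{16}\big)\,w_i$ for some $i$.

Otherwise $S$ is cyclic or belongs to a finite list. It then has a non-trivial
representation of bounded dimension, and Theorem~\ref{thm:1} gives
$d_i^2\le O(1)\,w_i$ for some $i$.

All the implied constants are absolute. Thus in every case $d_i^2\le cN^2w_i$
for some $i$, with an absolute constant $c$ which can be taken to be $32$ when
$N$ is large.
\end{proof}

\end{document}
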